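\documentclass[a4paper,12pt]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[top=3cm, bottom=2cm, left=2cm, right=2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\dd}{\,{\rm d}}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Cum}{Cum}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}

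\title{Kicked shears and the central limit theorem\\ in zero entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct a volume-preserving $\Ccal^\infty$ diffeomorphism of a closed $7$-dimensional manifold
which has zero topological entropy and satisfies the central limit theorem, with normalization $\sqrt{N}$,
for all Lipschitz observables. This answers a question of Dolgopyat, Dong, Kanigowski and N\'andori.
The map is a skew product over a circle rotation, whose fibres are moved by two transverse shears.
Conditionally on the rotation, its correlations can be made to decay at any prescribed subexponential rate.
\end{abstract}

The values of a smooth observable along an orbit of a hyperbolic map resemble a sequence of coin tosses:
their sum over $N$ steps fluctuates on the scale $\sqrt{N}$, with a Gaussian law. The usual explanation is
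that each step reveals a fixed amount of new information about the initial point, that is, the entropy is positive.
A map which only shears reveals information much more slowly, and the classical examples do not behave like coins.
Both the ergodic sums of the skew-shift~\cite{Marklof} and the ergodic integrals of horocycle flows~\cite{BF}
have non-Gaussian fluctuations.

\smallskip

Every aperiodic system has some square-integrable observable which obeys the central limit theorem~\cite{BD}.
It is much more demanding to ask this of all smooth observables at once.

\begin{definition}[Classical central limit theorem]
Let $F$ be a diffeomorphism of a closed manifold $\Omega$ which preserves a smooth probability measure $\mu$.
It satisfies the \emph{classical central limit theorem} if, for each smooth $f : \Omega \to \R$ with zero mean,
\[
\frac{1}{\sqrt{N}} \sum_{j=0}^{N-1} f \circ F^j
\]
converges in law to a centred Gaussian variable of some variance $\sigma^2(f) \geq 0$, and if $\sigma^2$ is not identically zero.
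\end{definition}

D.~Dolgopyat, C.~Dong, A.~Kanigowski and P.~N\'andori~\cite{DDKN} built, for each finite $r$, a $\Ccal^r$
diffeomorphism of zero entropy with this property. The dimension of their manifold tends to infinity with $r$,
and they asked whether there is a $\Ccal^\infty$ example. D.~Dolgopyat, B.~Fayad and A.~Kanigowski~\cite{DFK}
then solved the corresponding problem for flows, even in the analytic category, using surface flows with singularities.
To our knowledge, the question for diffeomorphisms has remained open. We answer it.

\begin{theorem}[Corollary of Theorem~\ref{thm:main}]
There is a volume-preserving $\Ccal^\infty$ diffeomorphism of a closed $7$-dimensional manifold which has zero
topological entropy and satisfies the classical central limit theorem. It also satisfies Donsker's invariance principle,
and both statements hold for all Lipschitz observables.
\end{theorem}

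A related phenomenon is Keplerian shear, as studied by D.~Thomine~\cite{Thomine}. When the fibres of a system
are translated at different speeds, correlations decay conditionally on the base, although the base does not mix
and no entropy is produced. The model is the transvection
\[
\begin{pmatrix} 1 & 1 \\ 0 & 1 \end{pmatrix}^N = \begin{pmatrix} 1 & N \\ 0 & 1 \end{pmatrix},
\]
which turns a difference of speeds of size $1/N$ into a difference of positions of size $1$.

\smallskip

Our example also has fast decay of conditional correlations, and involves a similar amplification. Before each application of the
transvection, we insert a transverse shear, or \emph{kick}, whose speed $v(x)$ depends on a point $x$ rotating on a circle.
In a suitable frame, $N$ steps still amount to a single transvection, followed by a diagonal matrix. The parameter $N$ of the
transvection is replaced by a sum $R_N$ of positive terms, the accumulated shear. As before, a change of speed of size $1/R_N$
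has an effect of size $1$. We use this effect to cancel a part of the Lyapunov exponent, and it turns out that doing so multiplies
$R_N$ by an exponentially large factor. The next correction is therefore exponentially cheaper.
The corrections converge in $\Ccal^\infty$ to a cocycle whose exponent is zero, but whose growth is as close to exponential as we like.
Two copies of this cocycle then drive a homogeneous space.

\smallskip

Several ingredients come from elsewhere. The scheme of a Diophantine rotation driving a rapidly mixing action of higher rank
is that of~\cite{DDKN}. There the acting group is abelian, which limits the regularity (see Subsection~\ref{subsec:abelian}).
Lowering the exponent of a smooth quasi-periodic cocycle by small perturbations at near-tangencies is an idea of Y.~Wang and
J.~You~\cite{WY}, who built on work of L.-S.~Young~\cite{Young}. Here positivity provides exact formulas for this operation,
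together with lower bounds at all points and all times. The passage from multiple mixing to Gaussian limits through cumulants
follows M.~Bj\"orklund and A.~Gorodnik~\cite{BG}.

\medskip
\noindent\textbf{\textsc{Organization of the article}}
\smallskip

Section~\ref{sec:general} contains the algebra of kicked shears, including the correction which we iterate.
In Section~\ref{sec:cocycle} we carry out the iteration and estimate the growth of the limit. These two sections are elementary.

\smallskip

In Section~\ref{sec:skew} we define the diffeomorphism, bound its conditional correlations and prove the limit theorem.
The one deep external result is the exponential multiple mixing of the fibre, which is stated as Theorem~\ref{thm:BEG}.

\smallskip

Section~\ref{sec:without} describes two things which such skew products cannot do.

\medskip
\noindent\textbf{\textsc{A note on the terminology}}
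\smallskip

In~\cite{Thomine}, correlations are conditioned on the invariant $\sigma$-algebra. Our map is ergodic, and its base rotates.
We condition on this rotation, and so we speak of conditional correlations and not of Keplerian shear in the strict sense.

\medskip
\noindent\textbf{\textsc{Open problems}}
\smallskip

Our example has a rotation as a factor, so it is not weakly mixing. A natural way to remove this factor is to suspend the map
and let the speed of the suspension depend on the fibre. We do not know whether the time-one map of such a flow can satisfy
the classical central limit theorem.

\smallskip

Exponential mixing forces a volume-preserving diffeomorphism to be Bernoulli~\cite{DKRH}. Theorem~\ref{thm:main} shows that
no subexponential rate of \emph{conditional} mixing forces positive entropy. It says nothing about unconditional rates.

\smallskip

Finally, the construction relies on bump functions, and does not give a real-analytic diffeomorphism.

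\section{General properties of kicked shears}
\label{sec:general}

Let $\T := \R/\Z$ and $\alpha := (\sqrt{5}-1)/2$. We write $x_j := x+j\alpha$ and $S_N \varphi (x) := \sum_{j=0}^{N-1} \varphi(x_j)$,
and we denote by $\|\cdot\|_\T$ the distance to $0$ in $\T$. We need two classical facts about the golden rotation. First,
\begin{equation}
\label{eq:dioph}
\|k\alpha\|_\T \geq \frac{1}{3|k|} \quad \text{for all } k \in \Z \setminus \{0\}.
\end{equation}
Second, by Koksma's inequality and the discrepancy bound for numbers of bounded type~\cite[Chapter~2]{KN},
there is an absolute constant $C$ such that
\begin{equation}
\label{eq:koksma}
\left| S_N \varphi (x) - N \int_\T \varphi \right| \leq C \TV(\varphi) \log (N+2),
\end{equation}
where $\TV$ is the total variation.

\smallskip

The \emph{kicked shear} with speed $v : \T \to \R$ is the $\SL_2(\R)$-valued cocycle
\[
A_v (x) := \begin{pmatrix} 1 & 1 \\ 0 & 1 \end{pmatrix} \begin{pmatrix} 1 & 0 \\ v(x) & 1 \end{pmatrix},
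\qquad
A_v^N (x) := A_v (x_{N-1}) \cdots A_v (x_0).
\]
A sequence $(\psi_j)$ solves the equation
\begin{equation}
\label{eq:recurrence}
\psi_{j+1} + \psi_{j-1} = (2+v(x_j)) \psi_j
\end{equation}
if and only if $A_v(x_j)$ maps $(\psi_j, \psi_j - \psi_{j-1})$ to $(\psi_{j+1}, \psi_{j+1}-\psi_j)$.
We shall prescribe a positive solution and deduce the speed from it; this is the usual ground state transform
of Schr\"odinger operators. Given $u \in \Ccal^\infty (\T, \R)$, put
\[
v[u](x) := e^{u(x)} + e^{-u(x-\alpha)} - 2,
\qquad
h_N := S_N u,
\qquad
R_N := \sum_{j=0}^{N-1} e^{-h_j - h_{j+1}}.
\]
With the convention $h_{-1}(x) := -u(x-\alpha)$, the sequence $\psi_j = e^{h_j(x)}$ solves~\eqref{eq:recurrence} for $v = v[u]$.
We call $R_N$ the \emph{accumulated shear}. It increases with $N$, and it equals $N$ when $u = 0$.

\begin{lemma}
\label{lem:frame}
Let $P(x) := \begin{pmatrix} 1 & 0 \\ 1-e^{-u(x-\alpha)} & 1 \end{pmatrix}$. For all $x \in \T$ and $N \geq 1$,
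\[
A_{v[u]}^N (x) = P(x_N) \begin{pmatrix} e^{h_N(x)} & 0 \\ 0 & e^{-h_N(x)} \end{pmatrix}
\begin{pmatrix} 1 & R_N(x) \\ 0 & 1 \end{pmatrix} P(x)^{-1}.
\]
\end{lemma}

\begin{proof}
We compute
\[
A_{v[u]}(x) P(x) = \begin{pmatrix} e^{u(x)} & 1 \\ e^{u(x)}-1 & 1 \end{pmatrix}
= P(x+\alpha) \begin{pmatrix} e^{u(x)} & 1 \\ 0 & e^{-u(x)} \end{pmatrix}.
\]
The formula follows by induction, since $e^{u(x_N)} e^{h_N} R_N + e^{-h_N} = e^{h_{N+1}} R_{N+1}$.
\end{proof}

The transvection always shears in the same direction. As a consequence, stronger kicks cannot destroy growth.

\begin{lemma}
\label{lem:comparison}
If $v(x_j) \geq v[u](x_j)$ for $0 \leq j < N$, then
\[
\|A_v^N(x)\| \geq \frac{e^{S_N u(x)}}{1+e^{\|u\|_\infty}}.
\]
\end{lemma}

\begin{proof}
Let $(\psi_j)$ solve~\eqref{eq:recurrence} for the speed $v$, with $\psi_0 = 1$ and $\psi_{-1} = e^{-u(x_{-1})}$.
By induction on $0 \leq j < N$, the terms are positive and
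\[
\frac{\psi_{j+1}}{\psi_j} = 2 + v(x_j) - \frac{\psi_{j-1}}{\psi_j} \geq 2 + v[u](x_j) - e^{-u(x_{j-1})} = e^{u(x_j)}.
\]
Hence $\psi_N \geq e^{S_N u(x)}$. The initial vector $(1, 1-\psi_{-1})$ has norm at most $1+e^{\|u\|_\infty}$.
\end{proof}

We come to the basic correction. It lowers the mean of $u$, at a price in $v[u]$ which is inversely proportional to the accumulated shear.

\smallskip

Let $L \geq 1$, and let $I \subset \T$ be an open interval whose translates $I+j\alpha$, $0 \leq j \leq L$, are pairwise disjoint.
Let $\varphi \geq 0$ be a smooth function with compact support in $I$. For $x \in I$ and $0 \leq j \leq L$, put
\begin{equation}
\label{eq:w}
w_j := 1 - (1-e^{-\varphi}) \frac{R_j}{R_L}
= \frac{1}{R_L} \left( \sum_{0 \leq k < j} e^{-\varphi-h_k-h_{k+1}} + \sum_{j \leq k < L} e^{-h_k-h_{k+1}} \right).
\end{equation}
Thus $1 = w_0 \geq w_1 \geq \dots \geq w_L = e^{-\varphi}$. The \emph{correction} of $u$ by $(I, L, \varphi)$ is the function $\tilde{u}$ given by
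\[
\tilde{u}(x_j) := u(x_j) + \log w_{j+1}(x) - \log w_j(x) \quad \text{for } x \in I \text{ and } 0 \leq j < L,
\]
and by $\tilde{u} := u$ elsewhere. It is smooth, because $w_j = 1$ outside the support of $\varphi$.

\begin{proposition}
\label{prop:correction}
The correction $\tilde{u}$ has the following properties.
\begin{enumerate}[(a)]
\item We have $\tilde{u} \leq u$, and $\tilde{u} = u - \varphi + b(\cdot+\alpha) - b$ for a function $b$ with $0 \leq b \leq \max \varphi$.
\item The difference $v[\tilde{u}] - v[u]$ vanishes outside $I \cup (I+L\alpha)$. For $x \in I$,
\[
(v[\tilde{u}] - v[u])(x) = - \frac{1-e^{-\varphi(x)}}{R_L(x)},
\qquad
(v[\tilde{u}] - v[u])(x_L) = \frac{(e^{\varphi(x)}-1) e^{-2h_L(x)}}{R_L(x)}.
\]
In particular, $v[\tilde{u}] \geq v[u]$ outside $I$.
\item On $I$, the accumulated shear of $\tilde{u}$ satisfies $\tilde{R}_L = e^{\varphi} R_L$.
\end{enumerate}
\end{proposition}

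\begin{proof}
The inequality in (a) holds because $w_j$ decreases with $j$. For the identity, take $b(x_j) := \varphi(x) + \log w_j(x)$
when $x \in I$ and $1 \leq j \leq L$, and $b := 0$ elsewhere.

\smallskip

The value of $v[u]$ at a point $y$ involves only $u(y)$ and $u(y-\alpha)$, so it can change only on the intervals $I+j\alpha$ with $0 \leq j \leq L$.
Fix $x \in I$. Put $\psi_j := e^{h_j(x)}$, and extend $(w_j)$ by $w_{-1} := w_0$ and $w_{L+1} := w_L$. By disjointness,
$\tilde{u}$ and $u$ agree at $x_{-1}$ and at $x_L$. The positive solution attached to $\tilde{u}$ is therefore $\psi_j w_j$, for $-1 \leq j \leq L+1$.
Let
\[
J_j := \psi_j \psi_{j+1} (w_j - w_{j+1}).
\]
Then $J_{-1} = J_L = 0$, and by~\eqref{eq:w} all the other $J_j$ are equal to $J := (1-e^{-\varphi})/R_L$.
For $0 \leq j \leq L$, Equation~\eqref{eq:recurrence} gives
\[
(v[\tilde{u}] - v[u])(x_j)
= \frac{\psi_{j+1}(w_{j+1}-w_j) + \psi_{j-1}(w_{j-1}-w_j)}{\psi_j w_j}
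= \frac{J_{j-1}-J_j}{\psi_j^2 w_j}.
\]
This proves (b). Property (c) is trivial if $\varphi(x) = 0$. Otherwise,
\[
\tilde{R}_L = \sum_{j=0}^{L-1} \frac{1}{\psi_j \psi_{j+1} w_j w_{j+1}}
= \frac{1}{J} \sum_{j=0}^{L-1} \left( \frac{1}{w_{j+1}} - \frac{1}{w_j} \right)
= \frac{e^\varphi - 1}{J} = e^\varphi R_L. \qedhere
\]
\end{proof}

The sums in~\eqref{eq:w} can be exponentially large. Since their terms are positive, their logarithms still have moderate derivatives.
Fix $r \geq 1$, and say that a real function $f$ has \emph{frequency at most $K$} if $|f^{(k)}| \leq K^k$ for $1 \leq k \leq r$.
No bound is imposed on $f$ itself.

\begin{lemma}
\label{lem:frequency}
There is a constant $C_r$, depending only on $r$, with the following properties.
\begin{enumerate}[(a)]
\item If $f$ and $g$ have frequencies at most $K$ and $K'$, then $f \pm g$ has frequency at most $K+K'$.
\item If $f$ has frequency at most $K$, then $|(e^f)^{(k)}| \leq (C_r K)^k e^f$ for $1 \leq k \leq r$.
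\item If $f_1, \ldots, f_p$ have frequency at most $K$, then $\log \sum_i e^{f_i}$ has frequency at most $C_r K$, whatever the value of $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (a) follows from $K^k + K'^k \leq (K+K')^k$. The quotient $(e^f)^{(k)}/e^f$ is a linear combination, with universal coefficients,
of products $\prod_i f^{(k_i)}$ with $k_i \geq 1$ and $\sum_i k_i = k$. This gives (b).
Summing (b), we see that $\Sigma := \sum_i e^{f_i}$ satisfies $|\Sigma^{(k)}| \leq (C_r K)^k \Sigma$.
Finally, $(\log \Sigma)^{(k)}$ is a universal linear combination of products $\prod_i (\Sigma^{(k_i)}/\Sigma)$ with $\sum_i k_i = k$.
This gives (c), after enlarging $C_r$.
\end{proof}

\section{Cocycles of almost exponential growth}
\label{sec:cocycle}

\subsection{Setting and main estimate}

Along an orbit which meets a correction, the product of matrices may retrace its steps. We arrange that, at any given length,
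this cannot happen to the orbits of both $x$ and $x+1/2$.

\begin{theorem}
\label{thm:cocycle}
Let $(\delta_N)_{N \geq 1}$ be a non-increasing sequence in $(0,1]$ which tends to $0$.
There exist $v \in \Ccal^\infty (\T, \R)$ and $c > 0$ such that
\begin{equation}
\label{eq:upper}
\lim_{N \to +\infty} \frac{1}{N} \max_{x \in \T} \log \|A_v^N(x)\| = 0
\end{equation}
and, for all $x \in \T$ and $N \geq 1$,
\begin{equation}
\label{eq:lower}
\max \left\{ \|A_v^N(x)\|, \ \|A_v^N(x+1/2)\| \right\} \geq c\, e^{N \delta_N / 8}.
\end{equation}
\end{theorem}

The rest of this section is devoted to the proof.

\subsection{The construction}

Fix an even function $\chi \in \Ccal^\infty (\R, [0,1])$, non-increasing on $\R_+$, equal to $1$ on $[-1/2,1/2]$
and with compact support in $(-1,1)$. Let $L_1 \geq 10^4$ be an integer, to be chosen in Lemma~\ref{lem:parameters}, and put
\[
L_{n+1} := L_n^{10},
\qquad
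I_n := \left( -\frac{1}{24 L_n}, \frac{1}{24 L_n} \right) \subset \T.
\]
By~\eqref{eq:dioph}, the intervals $I_n + j\alpha$ with $0 \leq j \leq L_n$ are pairwise disjoint.

\smallskip

We start from $u_0 := 1$, and write $\lambda_n := \int_\T u_n$ and $v_n := v[u_n]$. Suppose that $u_{n-1}$ has been defined.
Call step $n$ \emph{active} if $\lambda_{n-1} \geq \delta_{L_n}$. Put $\eta_n := 1/10$ if step $n$ is active,
and $\eta_n := L_n^{-1/4} \leq 1/10$ if it is not. Let
\[
\ell_n := \eta_n \lambda_{n-1} L_n,
\qquad
\varphi_n(x) := \ell_n \chi (24 L_n x) \quad (|x| \leq 1/2).
\]
We define $u_n$ as the correction of $u_{n-1}$ by $(I_n, L_n, \varphi_n)$. Note that $\varphi_n = \ell_n$ on $I_{n+1}$,
and that $u_n \leq 1$ for all $n$.

\begin{lemma}
\label{lem:parameters}
If $L_1$ is large enough, the following holds for all $n \geq 1$, uniformly on $\T$.
\begin{enumerate}[(a)]
\item The sequence $(\lambda_n)$ decreases to $0$. Moreover, $\lambda_n \geq \delta_{L_n}/4$ and $L_n^{1/2} \leq \ell_n \leq L_n$.
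\item For all $N \geq 0$, we have $|S_N u_n - N \lambda_n| \leq C_0 L_n \log(N+2)$, where $C_0$ is an absolute constant.
\item For all $N \geq L_n$, we have $S_N u_{n-1} \geq \frac{9}{10} \lambda_{n-1} N$ and $S_N u_n \geq \frac{1}{2} \lambda_{n-1} N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Proposition~\ref{prop:correction}(a),
\[
\lambda_n = \lambda_{n-1} - \int_\T \varphi_n = (1-\theta \eta_n) \lambda_{n-1},
\quad \text{where } \theta := \frac{1}{24} \int_\R \chi \in \left[ \frac{1}{24}, \frac{1}{12} \right].
\]
Hence $1 \geq \lambda_{n-1} \geq 2^{-n} \geq L_n^{-1/4}$, which gives the bounds on $\ell_n$.
The product of the factors $1-\theta\eta_n$ over all inactive steps is at least $1/2$.
If only finitely many steps were active, $(\lambda_n)$ would be bounded from below, and then all late steps would be active.
So there are infinitely many active steps, and $\lambda_n \to 0$.
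Step $1$ is active. If $m$ is the last active step with $m \leq n$, then
$\lambda_n \geq \lambda_{m-1}/4 \geq \delta_{L_m}/4 \geq \delta_{L_n}/4$.

\smallskip

(b) By Proposition~\ref{prop:correction}(a) again,
\begin{equation}
\label{eq:onestep}
|S_N u_m - S_N u_{m-1} + S_N \varphi_m| \leq \ell_m.
\end{equation}
We sum over $1 \leq m \leq n$, and apply~\eqref{eq:koksma} to each $\varphi_m$. The claim follows,
because $\TV(\varphi_m) = 2\ell_m$ and $\sum_{m \leq n} \ell_m \leq 2L_n$.

\smallskip

(c) The first inequality is trivial for $n=1$. For $n \geq 2$ and $N \geq L_n$, it follows from (b), since
\[
\frac{C_0 L_{n-1} \log(N+2)}{N} \leq C_0 L_n^{-9/10} \log(L_n+2) \leq \frac{L_n^{-1/4}}{10} \leq \frac{\lambda_{n-1}}{10}
\]
as soon as $L_1$ is large enough. This is our only condition on $L_1$.
Two visits of an orbit to $I_n$ are more than $L_n$ steps apart, so $S_N \varphi_n \leq \ell_n (N/L_n+1)$.
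For $N \geq L_n$, Equation~\eqref{eq:onestep} yields
\[
S_N u_n \geq \frac{9}{10} \lambda_{n-1} N - \frac{3 \ell_n N}{L_n} \geq \frac{6}{10} \lambda_{n-1} N. \qedhere
\]
\end{proof}

\subsection{Regularity}

The functions $u_n$ oscillate more and more. The speeds $v_n$ converge nonetheless, since each correction is made
where the previous one has accumulated a very large shear.

\begin{proposition}
\label{prop:smooth}
For each $r \geq 0$ there is a constant $C_r$ such that, for all $n \geq 2$,
\[
\|v_n - v_{n-1}\|_{\Ccal^r} \leq C_r L_n^{3r} e^{-\ell_{n-1}}.
\]
Consequently, $(v_n)$ converges in $\Ccal^\infty(\T, \R)$ to a function $v$, and $\sup_n \|u_n\|_\infty < +\infty$.
\end{proposition}

\begin{proof}
We write $R_N[u]$ to show the dependence on $u$. Let $n \geq 2$ and $x \in I_n$. Then $\varphi_{n-1}(x) = \ell_{n-1}$.
By the monotonicity of the accumulated shear and Proposition~\ref{prop:correction}(c),
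\begin{equation}
\label{eq:amplification}
R_{L_n}[u_{n-1}](x) \geq R_{L_{n-1}}[u_{n-1}](x) = e^{\ell_{n-1}} R_{L_{n-1}}[u_{n-2}](x) \geq e^{\ell_{n-1}-1}.
\end{equation}
The last inequality keeps only the first term of the sum, and uses $u_{n-2} \leq 1$.

\smallskip

We now control derivatives up to a fixed order $r \geq 1$; the constant $C_r$ may change from line to line.
Let $K_n$ be the least number such that $u_n$ has frequency at most $K_n$, so that $K_0 = 0$.
At step $n \geq 1$, let $h_j$, $w_j$ and $R := R_{L_n}$ be the quantities attached to $u_{n-1}$.
For $j \leq L_n$, the function $h_j$ has frequency at most $L_n K_{n-1}$.
Since $\ell_n \leq L_n$, the function $\varphi_n$ has frequency at most $C_r L_n^2$.
By~\eqref{eq:w} and Lemma~\ref{lem:frequency}, the functions $\log R$ and $\log w_j$ have frequency at most
$C_r (L_n K_{n-1} + L_n^2)$ on $I_n$. Therefore $K_n \leq C_r (L_n K_{n-1} + L_n^2)$. For $n \geq 2$, we have $L_{n-1}^3 \leq L_n$, whence
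\[
\frac{K_n}{L_n^3} \leq \frac{C_r}{L_n} \left( \frac{K_{n-1}}{L_{n-1}^3} + 1 \right).
\]
The sequence $(K_n/L_n^3)$ is thus bounded. Hence $\varphi_n$, $h_{L_n}$ and $\log R$ all have frequency at most $C_r L_n^3$ on $I_n$.

\smallskip

By Proposition~\ref{prop:correction}(b), the function $v_n - v_{n-1}$ is supported in $I_n \cup (I_n + L_n \alpha)$.
On each of these two intervals it is, up to a translation, a difference of two functions $e^f$, where $f$ is one of
\[
-\log R, \qquad -\varphi_n - \log R, \qquad -2h_{L_n} - \log R, \qquad \varphi_n - 2h_{L_n} - \log R.
\]
By Lemma~\ref{lem:parameters}(c), we have $0 \leq \varphi_n \leq \ell_n \leq 2h_{L_n}$.
So in all four cases $e^f \leq 1/R \leq e^{1-\ell_{n-1}}$, by~\eqref{eq:amplification}.
This is the case $r=0$, and Lemma~\ref{lem:frequency}(b) gives the bound on the derivatives.

\smallskip

Since $\ell_{n-1} \geq L_n^{1/20}$, these bounds are summable in $n$ for every $r$.
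Finally, the definition of $v[u]$ shows that $e^{\|u_n\|_\infty} \leq 2 + \|v_n\|_\infty$.
\end{proof}

\subsection{Growth}

\begin{proof}[Proof of Theorem~\ref{thm:cocycle}]
Let $v$ be the limit in Proposition~\ref{prop:smooth}. We compare $v$ with $v_n$, for a value of $n$ adapted to the length of the orbit.

\medskip
\textsc{Lower bound.}
\smallskip

Matrices of $\SL_2(\R)$ have norm at least $1$, so the values $N < L_1$ only affect the constant $c$.
Let $L_n \leq N < L_{n+1}$. Suppose that $x+i\alpha$ and $x+1/2+j\alpha$ both belong to $I_{n+1}$, with $0 \leq i,j < N$.
Then $i \neq j$, and by~\eqref{eq:dioph},
\[
\frac{1}{12 L_{n+1}} > \left\| (j-i)\alpha + \frac{1}{2} \right\|_\T \geq \frac{1}{2} \|2(j-i)\alpha\|_\T \geq \frac{1}{12 |j-i|},
\]
which is impossible. So there is $y \in \{x, x+1/2\}$ such that none of $y_0, \ldots, y_{N-1}$ lies in $I_{n+1}$.

\smallskip

For $m \geq n+1$, we have $I_m \subset I_{n+1}$, and $v_m \geq v_{m-1}$ outside $I_m$.
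Hence $v \geq v_n$ at the points $y_0, \ldots, y_{N-1}$. By Lemmas~\ref{lem:comparison} and~\ref{lem:parameters},
\[
\|A_v^N(y)\| \geq c\, e^{S_N u_n(y)} \geq c\, e^{\lambda_{n-1} N/2} \geq c\, e^{N\delta_N/8}.
\]
The constant $c$ does not depend on $n$, since $(u_n)$ is uniformly bounded. This proves~\eqref{eq:lower}.

\medskip
\textsc{Upper bound.}
\smallskip

Take $M := L_n^2$ and $E := C_0 L_n \log(M+2)$, so that $E/M \to 0$ as $n \to +\infty$.
By Lemma~\ref{lem:parameters}(b), we have $-E \leq S_j u_n \leq \lambda_n M + E$ for $0 \leq j \leq M$.
Thus $R_M[u_n] \leq M e^{2E}$, and Lemma~\ref{lem:frame} gives
\[
\|A_{v_n}^M(x)\| \leq C M e^{\lambda_n M + 3E} \quad \text{for all } x \in \T.
\]
Let $B_n$ be the set of points $x$ such that one of $x_0, \ldots, x_{M-1}$ lies in $I_{n+1} \cup (I_{n+1}+L_{n+1}\alpha)$.
Its measure is at most $M/L_{n+1}$, which tends to $0$. If $x \notin B_n$, then $v_{n+1} = v_n$ along this piece of orbit.
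Moreover, $\|v - v_{n+1}\|_\infty \leq C e^{-L_n^5}$ by Proposition~\ref{prop:smooth}.
Replacing the $M$ factors one at a time, we get, for $x \notin B_n$ and $n$ large,
\[
\|A_v^M(x) - A_{v_n}^M(x)\| \leq M C^M e^{-L_n^5} \leq 1.
\]
On $B_n$, we use the trivial bound $\|A_v^M\| \leq C^M$. Since $\lambda_n \to 0$, it follows that
\[
\frac{1}{M} \int_\T \log \|A_v^M(x)\| \dd x \longrightarrow 0 \quad \text{along } M = L_n^2.
\]

It remains to make this uniform, by a standard argument. Given $\varepsilon > 0$, fix $M$ such that the last quantity is less than $\varepsilon$. Then
\[
\log \|A_v^N(x)\| \leq \sum_{0 \leq i < \lfloor N/M \rfloor} \log \|A_v^M(x+iM\alpha)\| + CM.
\]
The rotation by $M\alpha$ is uniquely ergodic, so the right-hand side is at most $2\varepsilon N$ for large $N$, uniformly in $x$.
This proves~\eqref{eq:upper}.
\end{proof}

\section{Skew products with homogeneous fibres}
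\label{sec:skew}

\subsection{Setting and main theorem}

Let $G := \PSL_2(\R) \times \PSL_2(\R)$. For $g = (g',g'') \in G$, put $|g| := \log \max\{\|g'\|, \|g''\|\}$, with the Euclidean operator norm.
This quantity is non-negative and subadditive, and $|g^{-1}| = |g|$. Hence $|g_1 g_2^{-1}|$ is a pseudo-distance between $g_1$ and $g_2$.

\smallskip

Let $\Gamma < G$ be an irreducible cocompact lattice. The quotient $Y := G/\Gamma$ is a closed manifold of dimension $6$.
We endow it with the invariant probability measure $\nu$, and with the metric induced by a right-invariant Riemannian metric on $G$.
The map $y \mapsto gy$ is then Lipschitz, with constant at most $\|\Ad(g)\| \leq C e^{2|g|}$.
Lipschitz norms always include the supremum norm.

\smallskip

The action of $G$ on $Y$ has a strong spectral gap, by a theorem of D.~Kelmer and P.~Sarnak~\cite{KS}.
The theorem of M.~Bj\"orklund, M.~Einsiedler and A.~Gorodnik on quantitative multiple mixing~\cite{BEG} therefore applies, and reads as follows.

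\begin{theorem}[\cite{BEG, KS}]
\label{thm:BEG}
For each $k \geq 2$, there exist $r \geq 1$ and $\beta, C > 0$ such that, for all smooth functions $f_1, \ldots, f_k$ on $Y$ and all $g_1, \ldots, g_k \in G$,
\begin{equation}
\label{eq:multiple}
\left| \int_Y \prod_{i=1}^k f_i(g_i y) \dd \nu(y) - \prod_{i=1}^k \int_Y f_i \dd \nu \right|
\leq C e^{-\beta \Delta} \prod_{i=1}^k \|f_i\|_{\Ccal^r},
\qquad \Delta := \min_{i \neq j} |g_i g_j^{-1}|.
\end{equation}
\end{theorem}

The same estimate holds for Lipschitz functions and Lipschitz norms, with a smaller $\beta$.
Indeed, mollifying at scale $s \leq 1$ changes a function of Lipschitz norm $1$ by $O(s)$, and gives it a $\Ccal^r$ norm in $O(s^{-r})$.
It is then enough to take $s = e^{-\beta\Delta/(kr+1)}$. From now on, we use~\eqref{eq:multiple} in this form.

\smallskip

Let $\Omega := \T \times Y$ and $\mu := \Leb \otimes \nu$. Given $v \in \Ccal^\infty(\T,\R)$, we define
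\[
\bA(x) := \big( A_v(x), A_v(x+1/2) \big) \in G,
\qquad
F(x,y) := (x+\alpha, \bA(x) y).
\]
This is a $\Ccal^\infty$ diffeomorphism which preserves $\mu$. For $N \geq 0$, we have $F^N(x,y) = (x_N, \bA^N(x) y)$,
where $\bA^N(x) = (A_v^N(x), A_v^N(x+1/2))$.

\smallskip

For a real function $f$ on $\Omega$, let $\bar{f}(x) := \int_Y f(x,y) \dd \nu(y)$ and $f^0 := f - \bar{f}$.
The conditional correlations are
\[
\Cov_N (f_1, f_2 \,|\, x) := \int_Y f_1^0(x,y) \, f_2^0 (F^N(x,y)) \dd \nu(y).
\]

\begin{theorem}
\label{thm:main}
Let $(\varepsilon_N)_{N \geq 1}$ be a sequence of positive numbers which tends to $0$.
There exists $v \in \Ccal^\infty(\T,\R)$ for which $F$ has the following properties.
\begin{enumerate}[(i)]
\item We have $\frac{1}{N} \log \|DF^N\|_\infty \to 0$. In particular, $F$ has zero topological entropy.
\item There is $C>0$ such that, for all Lipschitz functions $f_1, f_2$, all $x \in \T$ and all $N \geq 1$,
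\[
|\Cov_N(f_1,f_2 \,|\, x)| \leq C e^{-N\varepsilon_N} \|f_1\|_{\Lip} \|f_2\|_{\Lip}.
\]
\item Let $f : \Omega \to \R$ be Lipschitz, with $\int f \dd \mu = 0$. The series
\[
\sigma^2(f) := \sum_{n \in \Z} \int_\Omega f^0 \cdot f^0 \circ F^n \dd \mu
\]
converges absolutely. Define $W_N(t) := N^{-1/2} \sum_{0 \leq j < Nt} f \circ F^j$ when $Nt$ is an integer, and interpolate linearly.
Then $W_N$ converges in law, in $\Ccal([0,1],\R)$, to $\sigma(f)$ times a standard Brownian motion.
This holds under $\mu$, and also under $\delta_x \otimes \nu$ for every $x \in \T$.
\item We have $\sigma^2(f) = 0$ if and only if $f = \xi \circ F - \xi$ for some $\xi \in L^2(\mu)$.
There are smooth functions $f$ with $\sigma^2(f) > 0$.
\end{enumerate}
\end{theorem}

We obtain $v$ by applying Theorem~\ref{thm:cocycle} to the sequence
\[
\delta_N := \min \Big\{ 1, \ \max \big\{ N^{-1/2}, \ \sup_{M \geq N} \sqrt{\varepsilon_M} \big\} \Big\}.
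\]
Then $\max_x |\bA^N(x)| = o(N)$ and, for all $x \in \T$ and $N \geq 1$,
\begin{equation}
\label{eq:escape}
|\bA^N(x)| \geq \frac{N\delta_N}{8} - C \geq \frac{\sqrt{N}}{8} - C.
\end{equation}
We prove the four assertions in turn.

\subsection{Entropy and speed of mixing}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i) and (ii)]
We trivialize the tangent bundle of $Y$ by right-invariant vector fields. The derivative of $\bA^N(x)y$ with respect to $y$
is then $\Ad(\bA^N(x))$, and its derivative with respect to $x$ is
\[
\sum_{j=0}^{N-1} \Ad \big( \bA^{N-1-j}(x_{j+1}) \big) \big( \bA'(x_j) \bA(x_j)^{-1} \big).
\]
By~\eqref{eq:upper}, both are bounded by $e^{o(N)}$, uniformly on $\Omega$.
The topological entropy of $F^N$ is at most $7 \log \|DF^N\|_\infty$, and it equals $N$ times that of $F$. This proves (i).

\smallskip

Apply~\eqref{eq:multiple}, with $k=2$, to the functions $f_1^0(x,\cdot)$ and $f_2^0(x_N,\cdot)$, which have zero mean on $Y$.
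Together with~\eqref{eq:escape}, this gives
\begin{equation}
\label{eq:covariance}
|\Cov_N(f_1,f_2 \,|\, x)| \leq C e^{-\beta N \delta_N/8} \|f_1\|_{\Lip} \|f_2\|_{\Lip}.
\end{equation}
For large $N$, we have $\beta \delta_N/8 \geq \beta \sqrt{\varepsilon_N}/8 \geq \varepsilon_N$. This proves (ii).
\end{proof}

Since $N\delta_N \geq \sqrt{N}$, the right-hand side of~\eqref{eq:covariance} decays faster than any power of $N$.

\subsection{Gaussian fluctuations}

Recall that the joint cumulant of bounded random variables $X_1, \ldots, X_k$ is
\[
\Cum(X_1, \ldots, X_k) := \sum_{\mathcal{P}} (-1)^{|\mathcal{P}|-1} (|\mathcal{P}|-1)! \prod_{B \in \mathcal{P}} \E \Big( \prod_{i \in B} X_i \Big),
\]
where $\mathcal{P}$ ranges over the partitions of $\{1,\ldots,k\}$. It is multilinear, and it vanishes whenever the variables
can be split into two non-empty independent families. We write $\Cum_k(X) := \Cum(X,\ldots,X)$.
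The next lemma is the clustering argument of~\cite{BG}, in the form we need.

\begin{lemma}
\label{lem:cumulant}
For each $k \geq 2$, there exist $\gamma, C > 0$ with the following property. Let $f_1, \ldots, f_k$ be functions on $Y$ of Lipschitz norm at most $1$,
let $g_1, \ldots, g_k \in G$, and put $X_i(y) := f_i(g_i y)$. Then, under $\nu$,
\[
|\Cum(X_1,\ldots,X_k)| \leq C e^{-\gamma D}, \qquad D := \max_{i,j} |g_i g_j^{-1}|.
\]
\end{lemma}

\begin{proof}
We may assume that $D>0$. Let $\beta$ be such that the Lipschitz form of~\eqref{eq:multiple} holds for all orders up to $k$, and put $\Lambda := 2+4k/\beta$.
The $k^2$ intervals $(D\Lambda^{-s-1}, D\Lambda^{-s}]$, $1 \leq s \leq k^2$, are disjoint.
So one of them, say $(\tau/\Lambda, \tau]$, contains none of the numbers $|g_i g_j^{-1}|$.

\smallskip

Write $i \sim j$ if $|g_i g_j^{-1}| \leq \tau/\Lambda$. Since $2\tau/\Lambda \leq \tau$, this is an equivalence relation.
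Indices in different classes satisfy $|g_i g_j^{-1}| > \tau$. There are at least two classes, because $D > \tau$.
In each class $Q$, choose one index, and denote the corresponding group element by $g_Q$.
For any $B \subset \{1,\ldots,k\}$, we can write
\[
\prod_{i \in B \cap Q} X_i(y) = f_{B,Q}(g_Q y),
\qquad
f_{B,Q}(y) := \prod_{i \in B \cap Q} f_i(g_i g_Q^{-1} y),
\]
and $\|f_{B,Q}\|_{\Lip} \leq C e^{2\tau/\Lambda}$. By~\eqref{eq:multiple},
\[
\Big| \E \Big( \prod_{i \in B} X_i \Big) - \prod_Q \E \Big( \prod_{i \in B \cap Q} X_i \Big) \Big|
\leq C e^{2k\tau/\Lambda - \beta\tau} \leq C e^{-\beta\tau/2}.
\]
Up to this error, the moments which enter the cumulant are those of a family in which the classes are independent.
The cumulant of such a family is zero. As $\tau \geq D\Lambda^{-k^2}$, the lemma holds with $\gamma := \beta\Lambda^{-k^2}/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
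Put $c_n(x) := \Cov_n(f,f \,|\, x)$ for $n \geq 0$. These functions are continuous, and $\sum_n n\|c_n\|_\infty < +\infty$ by~\eqref{eq:covariance}.
Hence the series defining $\sigma^2(f)$ converges absolutely, and
\[
\sigma^2(f) = \int_\T c_0 + 2 \sum_{n \geq 1} \int_\T c_n.
\]
The function $\bar{f}$ is Lipschitz on $\T$ and has zero mean. By~\eqref{eq:koksma}, its contribution to $W_N$ is uniformly $O(N^{-1/2} \log N)$.
We may therefore assume that $f = f^0$.

\smallskip

Fix $x \in \T$, and consider the centred random variables $X_j(y) := f(x_j, \bA^j(x) y)$ on $(Y,\nu)$.
For $i<j$, we have $\bA^j(x) \bA^i(x)^{-1} = \bA^{j-i}(x_i)$. Lemma~\ref{lem:cumulant} and~\eqref{eq:escape} then give, for each $k \geq 2$,
\[
|\Cum(X_{j_1}, \ldots, X_{j_k})| \leq C \exp \Big( -\frac{\gamma}{8} \max_{p} |j_p - j_1|^{1/2} \Big).
\]
The right-hand side is summable over $(j_2, \ldots, j_k)$. By multilinearity, for every finite set $J$ of times and all coefficients $|a_j| \leq 1$,
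\begin{equation}
\label{eq:cumulants}
\Big| \Cum_k \Big( \sum_{j \in J} a_j X_j \Big) \Big| \leq C_k |J|,
\end{equation}
where $C_k$ depends only on $k$, $f$ and $F$.

\medskip
\textsc{Finite-dimensional distributions.}
\smallskip

Let $a$ be a step function on $[0,1]$, and $Z_N := N^{-1/2} \sum_{0 \leq j<N} a(j/N) X_j$.
By~\eqref{eq:cumulants}, the cumulants of $Z_N$ of order $k \geq 3$ are $O(N^{1-k/2})$, and so tend to $0$.
For the variance, note that $\E(X_j X_{j+n}) = c_n(x_j)$. For each fixed $n \geq 0$, unique ergodicity of the rotation,
applied on each step of $a$, gives
\[
\lim_{N \to +\infty} \frac{1}{N} \sum_{0 \leq j < N-n} a\Big(\frac{j}{N}\Big) a\Big(\frac{j+n}{N}\Big) c_n(x_j)
= \int_0^1 a^2 \cdot \int_\T c_n.
\]
By dominated convergence in $n$, we get $\E(Z_N^2) \to \sigma^2(f) \int_0^1 a^2$.
All the moments of $Z_N$ thus converge to those of the centred Gaussian law with this variance, and $Z_N$ converges to that law.
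Up to an error in $O(N^{-1/2})$, every linear combination of values of $W_N$ has the form $Z_N$.
So the finite-dimensional distributions of $W_N$ have the stated limits.

\medskip
\textsc{Tightness.}
\smallskip

A centred variable $X$ satisfies $\E(X^4) = 3\Cum_2(X)^2 + \Cum_4(X)$.
Hence~\eqref{eq:cumulants} gives $\E(|W_N(t)-W_N(s)|^4) \leq C|t-s|^2$, first when $Ns$ and $Nt$ are integers,
and then for all $s$ and $t$ by interpolation. Kolmogorov's criterion shows that $(W_N)$ is tight.

\smallskip

This proves the convergence under $\delta_x \otimes \nu$. The limit does not depend on $x$, so the convergence under $\mu$ follows by integrating over $\T$.
\end{proof}

\subsection{The variance}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iv)]
If $f = \xi \circ F - \xi$ with $\xi \in L^2(\mu)$, then $W_N(1) \to 0$ in $L^2(\mu)$, so $\sigma^2(f) = 0$.
Conversely, assume that $\sigma^2(f) = 0$. Since $\sum_n n \|c_n\|_\infty < +\infty$,
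\[
\Big\| \sum_{j=0}^{N-1} f^0 \circ F^j \Big\|_{L^2}^2 = N\sigma^2(f) + O(1) = O(1).
\]
A function whose ergodic sums are bounded in $L^2$ is a coboundary in $L^2$, so $f^0$ is one.
The Fourier coefficients $(b_k)$ of the Lipschitz function $\bar{f}$ satisfy $b_0 = 0$ and $\sum_k k^2 |b_k|^2 < +\infty$.
By~\eqref{eq:dioph}, $\bar{f}$ is also a coboundary in $L^2$. Hence so is $f$.

\smallskip

Now let $\zeta$ be a non-zero smooth real function on $Y$ with zero mean, seen as a function on $\Omega$.
Put $\rho_n := \int_\Omega \zeta \cdot \zeta \circ F^n \dd \mu$. This sequence is summable by~\eqref{eq:covariance}, so
\[
H(t) := \sum_{n \in \Z} \rho_n \cos(2\pi n t)
\]
is continuous on $\T$. Its mean is $\rho_0 > 0$. The multiples of $\alpha$ are dense, so $H(k\alpha) > 0$ for some integer $k$.
Let $f_1(x,y) := \cos(2\pi k x) \zeta(y)$ and $f_2(x,y) := \sin(2\pi k x) \zeta(y)$. Then $f_i = f_i^0$, and
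\[
f_1 \cdot f_1 \circ F^n + f_2 \cdot f_2 \circ F^n = \cos(2\pi k n \alpha) \, \zeta \cdot \zeta \circ F^n.
\]
Therefore $\sigma^2(f_1) + \sigma^2(f_2) = H(k\alpha) > 0$.
\end{proof}

\begin{remark}
By~\eqref{eq:covariance}, $\sigma^2$ is a continuous non-negative quadratic form on the space of smooth functions with zero mean.
Its zero set is thus a proper closed subspace, and the limit law is non-degenerate for an open and dense set of observables.
Moreover, (iii) implies that the ergodic averages of every Lipschitz function converge in measure to its mean, so $F$ is ergodic.
\end{remark}

\section{Limits of the method}
\label{sec:without}

We close with two observations. The first explains why we needed two shears which do not commute.
The second shows that the rates in Theorem~\ref{thm:main}(ii) are the best possible for maps of this form.

\subsection{Commuting flows}
\label{subsec:abelian}

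Let $(\Phi_t)_{t \in \R^d}$ be a smooth action on a closed manifold, and let $\tau \in \Ccal^\infty(\T, \R^d)$ have mean $\bar{\tau}$.
By~\eqref{eq:dioph}, we can write $\tau = \bar{\tau} + b(\cdot+\alpha) - b$ with $b$ smooth.
The change of variables $(x,y) \mapsto (x, \Phi_{-b(x)} y)$ conjugates the skew product $(x,y) \mapsto (x+\alpha, \Phi_{\tau(x)} y)$
to the direct product $(x,y) \mapsto (x+\alpha, \Phi_{\bar{\tau}} y)$.

\smallskip

In particular, if $\bar{\tau} = 0$, the fibres do not move at all in the new coordinates.
The same happens over any Diophantine rotation of a torus. This is why the examples of~\cite{DDKN}, in which $\tau$ has zero mean
and unbounded ergodic sums, are only finitely differentiable. Theorem~\ref{thm:cocycle} shows that smooth $\SL_2(\R)$-valued cocycles escape this rigidity.

\subsection{Exponential rates}

\begin{proposition}
Let $\bA : \T \to G$ be a smooth cocycle with $\max_x |\bA^N(x)| = o(N)$, and let $F$ be the associated skew product.
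There are no constants $C, c > 0$ such that
\[
|\Cov_N(f_1,f_2 \,|\, x)| \leq C e^{-cN} \|f_1\|_{\Lip} \|f_2\|_{\Lip}
\]
for all Lipschitz functions $f_1, f_2$, all $x \in \T$ and all $N \geq 1$.
\end{proposition}

\begin{proof}
Let $\zeta$ be a non-zero Lipschitz function on $Y$ with zero mean. Take $f_1(x,y) := \zeta(\bA^N(0) y)$ and $f_2(x,y) := \zeta(y)$.
Then $\Cov_N(f_1,f_2 \,|\, 0) = \int_Y \zeta^2 \dd \nu$ for every $N$, whereas $\|f_1\|_{\Lip} = e^{o(N)}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BEG}
M.~Bj\"orklund, M.~Einsiedler and A.~Gorodnik,
\emph{Quantitative multiple mixing},
Journal of the European Mathematical Society, \textbf{22} (2020), 1475--1529.

\bibitem{BG}
M.~Bj\"orklund and A.~Gorodnik,
\emph{Central limit theorems for group actions which are exponentially mixing of all orders},
Journal d'Analyse Math\'ematique, \textbf{141} (2020), 457--482.

\bibitem{BF}
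A.~Bufetov and G.~Forni,
\emph{Limit theorems for horocycle flows},
Annales Scientifiques de l'\'Ecole Normale Sup\'erieure, \textbf{47} (2014), 851--903.

\bibitem{BD}
R.~Burton and M.~Denker,
\emph{On the central limit theorem for dynamical systems},
Transactions of the American Mathematical Society, \textbf{302} (1987), 715--726.

\bibitem{DDKN}
D.~Dolgopyat, C.~Dong, A.~Kanigowski and P.~N\'andori,
\emph{Flexibility of statistical properties for smooth systems satisfying the central limit theorem},
Inventiones Mathematicae, \textbf{230} (2022), 31--120.

\bibitem{DFK}
D.~Dolgopyat, B.~Fayad and A.~Kanigowski,
\emph{Smooth zero entropy flows satisfying the classical central limit theorem},
arXiv preprint, 2022.

\bibitem{DKRH}
D.~Dolgopyat, A.~Kanigowski and F.~Rodriguez Hertz,
\emph{Exponential mixing implies Bernoulli},
Annals of Mathematics, \textbf{199} (2024), 1225--1292.

\bibitem{KS}
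D.~Kelmer and P.~Sarnak,
\emph{Strong spectral gaps for compact quotients of products of $\PSL(2,\R)$},
Journal of the European Mathematical Society, \textbf{11} (2009), 283--313.

\bibitem{KN}
L.~Kuipers and H.~Niederreiter,
\emph{Uniform distribution of sequences},
Wiley, New York, 1974.

\bibitem{Marklof}
J.~Marklof,
\emph{Limit theorems for theta sums},
Duke Mathematical Journal, \textbf{97} (1999), 127--153.

\bibitem{Thomine}
D.~Thomine,
\emph{Keplerian shear in ergodic theory},
arXiv:1802.01418, Feb.\ 2018.

\bibitem{WY}
Y.~Wang and J.~You,
\emph{Examples of discontinuity of Lyapunov exponent in smooth quasiperiodic cocycles},
Duke Mathematical Journal, \textbf{162} (2013), 2363--2412.

\bibitem{Young}
L.-S.~Young,
\emph{Lyapunov exponents for some quasi-periodic cocycles},
Ergodic Theory and Dynamical Systems, \textbf{17} (1997), 483--504.

\end{thebibliography}
\end{document}
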